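\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\fC}{\mathfrak C}\newcommand{\fQ}{\mathfrak Q}
\newcommand{\bM}{\mathbf M}\newcommand{\bL}{\mathbf L}\newcommand{\bH}{\mathbf H}
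\newcommand{\bK}{\mathbf K}\newcommand{\bF}{\mathbf F}
\newcommand{\DR}{\widehat{\mathrm{DR}}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\red}{\mathrm{red}}\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Gr}{Gr}

\title{A degeneration formula for surface counting on Calabi--Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a degeneration formula in Chow groups for Hilbert schemes of subschemes of dimension at most two on Calabi--Yau 4-folds. It applies to Oh--Thomas classes and to the reduced classes of Bae, Kool and Park. The 4-folds need not be local, and the Hilbert scheme of the divisor need not be a critical locus. For compatibly oriented projective degenerations, reduced along deformations that fix the divisor, we express the invariants as pairings of relative invariants of the two components.
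\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background/Motivation}
Li and Wu \cite{LW} proved a degeneration formula for Donaldson--Thomas invariants of 3-folds. Cao, Zhao and Zhou \cite{CZZ} proved an analogue in Chow groups for Calabi--Yau 4-folds degenerating to $Y_-\cup_DY_+$. They assume that
\begin{enumerate}
\item[(a)] the subschemes have dimension at most one;
\item[(b)] the derived Hilbert scheme of $D$ is a global critical locus $\mathbf{Crit}(\phi)$, and the ambient space has an automorphism reversing the sign of $\phi$;
\item[(c)] the 4-folds are canonical bundles of 3-folds.
\end{enumerate}
A $K$-theoretic version is given in \cite{CTZ}. Liu \cite{Liu} removes (b) and allows normal crossings degenerations. He works in Borel--Moore homology and relies on Lagrangian classes announced by Khan, Kinjo, Park and Safronov. He keeps (a) and (c), and lists surfaces as an open direction.

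In this paper we remove (a), (b) and (c) for simple degenerations. Our main concern is surfaces, which raise three difficulties. First, the symplectic form of a family need not be exact \cite[Rmk.~6.2.5]{Park2}, so the isotropic condition behind the family invariants of \cite{CZZ} is not available. Second, the boundary moduli spaces parametrize curves in $D$, and no critical chart is given for them. Third, on a compact 4-fold the Oh--Thomas class of a surface class usually vanishes, and one must use the \emph{reduced} class of Bae, Kool and Park \cite{BKP}. To our knowledge, no degeneration formula was known for surfaces, reduced or not.

\subsection{Expanded degenerations and family invariants}
To include reduced classes, we let a degeneration over a pointed curve $(C,0)$ depend on an auxiliary smooth variety $S$. Thus we have a Calabi--Yau family $X\to C\times S$ (Setting~\ref{setting}). Its Hilbert stack carries a quadratic form $G$ on $T_S$. Let $\cH$ be the open substack where $G$ is nondegenerate. Each fibre $\cH_c$, $c\in C$, has a class $[\cH_c]^{\red}$.
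\begin{itemize}
\item If $S$ is a point, $\cH$ is the whole Hilbert stack, and for $c\ne0$ the class is that of Oh--Thomas.
\item If $X_{c,s}$ is smooth and projective and $T_sS$ is complementary to the tangent space of the Hodge locus of a surface class, then in that class we get the reduced cycle of \cite{BKP}.
\end{itemize}
We use Chow groups $A_*(-,o)$ twisted by the orientation cover, so no orientation is assumed. Any orientation, such as the canonical one of \cite{CZZ} in the local case, untwists them.

\begin{theorem}[Family invariants, Theorem~\ref{thm:family}]
There is a class $[\cH]^{\red}\in A_*(\cH,o)$ such that $i_c^![\cH]^{\red}=[\cH_c]^{\red}$ for every $c\in C$. The surface classes are not assumed to stay of Hodge type.
\end{theorem}

\subsection{Expanded pairs and relative invariants}
Let $\bM$ be the derived Hilbert scheme of $D/S$. Let $\bL_\pm$ be the derived Hilbert stacks of $(Y_\pm,D)$ over the stack $\cA$ of expanded pairs. We replace assumption (b) by the following result.

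\begin{theorem}[Lagrangian covers, Theorem~\ref{thm:cover}]
There are a smooth surjection $\rho:\bM'\to\bM$ and a closed embedding of $\bM'$ in a smooth affine $S$-scheme $W$ such that $\bM'\to\bM\times_SW$ is Lagrangian over $W$. In any prescribed range of codimensions, one can arrange that $\rho^*$ has a left inverse $\epsilon$ on Chow groups, after every base change.
\end{theorem}

Consequently $r_\pm:\bL_\pm\times_{\bM}\bM'\to W\times\cA$ is $(-2)$-shifted symplectic. The relative invariants are the square root pullbacks along $r_\pm$. If $S$ is a point, $W$ carries a function $\phi$, and these pullbacks are defined on $A_*(Z(\phi)\times\cA)$, as in \cite{CZZ}.

\subsection{Degeneration formulae}
Let $n:\cH^\dagger\to\cH_0$ parametrize subschemes with a marked singular divisor. It is open in a disjoint union of stacks $L_-\times_ML_+$. Each connected component $\Xi$ of $\cH^\dagger$ lies over one point $s\in S$, and $G$ is constant on it. Give the inclusion $j:\{s\}\to S$ the symmetric obstruction theory $(T_sS[-1],-G)$, and let $\Delta:W\to W\times W\times S$ be the diagonal.

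\begin{theorem}[Degeneration formula, Theorem~\ref{thm:main}]\label{intro:main}
In Setting~\ref{setting}, for subschemes of dimension at most two, we have
\[
i_c^![\cH]^{\red}=[\cH_c]^{\red}\quad(c\neq0),\qquad i_0^![\cH]^{\red}=n_*\sum_\Xi[\Xi]^{\red},
\]
\[
[\Xi]^{\red}=\epsilon\Big(\sqrt{(r_-\times r_+\times j)^!}\,[\Delta(W)\times\cA^2]\,\Big|_{\Xi\times_MM'}\Big).
\]
\end{theorem}

If $S$ is a point, the factor $j$ disappears. If in addition $\bM$ is a critical locus, one may take $\rho=\epsilon=\mathrm{id}$. This extends the formula of \cite{CZZ} to surfaces.

As in \cite{CZZ}, the last operator is attached to the product of the two sides. The next result separates them. It holds in particular when $S$ is a point.

\begin{theorem}[Numerical formula, Theorem~\ref{thm:num}]\label{intro:num}
Suppose that $X\to C\times S$ is projective, $S=S_-\times S_+$, the divisor $D$ is constant, and $Y_\pm$ depends only on $S_\pm$. Suppose that compatible orientations are given. Then there are finite-dimensional spaces $\mathsf V^\pm$ and a pairing between them, built from the Hilbert scheme of $D$ and its orientation data. There are also reduced relative invariants $\mathsf Z_\pm(-)\in\mathsf V^\pm$, built from $(Y_\pm,D)$. For an insertion $\alpha$ which splits as $\sum_i\alpha^i_-\alpha^i_+$ with even factors,
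\[
\int_{[\cH_c]^{\red}}\alpha=\sum_{\mathrm{splittings}}\ \sum_i\big\langle\mathsf Z_-(\alpha_-^i),\mathsf Z_+(\alpha^i_+)\big\rangle .
\]
If $\dim S>0$, then $c$ is taken near $0$ and only components specializing to $\cH_0$ are counted.
\end{theorem}

\subsection{Applications}
A nonzero reduced class on the singular fibre forces surfaces to exist on smooth fibres (Corollary~\ref{cor:smooth}). This is a counterpart, for degenerations, of the variational Hodge theorem of \cite{BKP}. In Example~\ref{ex:plane} we degenerate a plane in a sextic 4-fold. Its $19$ obstructions split as $7+12$ between the two components.

\subsection{Related works and remaining questions}
Defining relative invariants by a symplectic structure over $W$ is an idea of \cite{CZ,CZZ}. Our potentials are formal versions of the functions underlying Park's locked forms \cite{Park2}. Reducing by a transversal family is the algebraic twistor method used in \cite{BKP}. Local versions of our covers appear in \cite{Park2}. The Witt class of the tangent complex, which obstructs a global chart, already appears in \cite{BG}. Our computation with degeneracy loci follows the method of \cite{Pra}. In \S\ref{sec:num} we combine the real splitting of \cite{BJ,OT2} with specialization of a potential to the normal cone. The latter is used in $K$-theory in \cite{CTZ,CO}, and belongs to the circle of ideas of Khan, Kinjo, Park and Safronov. We do not use their announced results.

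Several things are not proved here. We reduce only along algebraic families, and we do not treat classes for which $G$ degenerates at $c=0$. Constant rank is also assumed in \cite{BKP} for smooth families. When $S$ moves $D$, we prove Theorem~\ref{intro:main} but no bilinear formula. Finally, we do not construct the compatible orientations of Theorem~\ref{intro:num}, and the spaces $\mathsf V^\pm$ depend on the chosen cover.

\section{Recollection of Hilbert stacks and square root pullbacks}

We work over $\C$, with rational coefficients for Chow groups and cohomology. Derived stacks are written in bold and their truncations in italics. The completed derived de Rham complex is $\DR$, and $\Fil^p$ is its Hodge filtration. A closed 2-form of degree $k$ is a cocycle of degree $k+2$ in $\Fil^2\DR$. A Lagrangian structure is a nondegenerate null-homotopy of its pullback \cite{PTVV}.

\subsection{Relative Hilbert stacks}

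\begin{setting}\label{setting}
Let $C$ be a smooth connected affine curve with an \'etale function $t$ having a single zero $0$. Let $S$ be a smooth connected affine variety. Let $X\to C\times S$ be flat of relative dimension $4$, with trivialized relative dualizing sheaf. We assume:
\begin{enumerate}
\item over $0\times S$ the family is $Y_-\cup_DY_+$, with $Y_\pm$ and $D$ smooth over $S$ with connected fibres;
\item the family is smooth away from $D$, and \'etale locally of the form $xy=t$ along $D$;
\item $X$ is open in a projective family $\bar X$ satisfying (1) and (2), not necessarily Calabi--Yau.
\end{enumerate}
We fix a polarization of $\bar X$ and a Hilbert polynomial $P$. All subschemes have proper support of dimension at most two.
\end{setting}

Condition (3) serves only to ensure finiteness and quasi-projectivity. It holds for projective families, and for canonical bundles over open subsets of projective simple degenerations of 3-folds. We use the following facts from \cite{LW} and \cite[\S\S2, 3, 5.4]{CZZ}.

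\smallskip\noindent(H1) The stack $\cC\to C$ of expanded degenerations has smooth charts $\A^{k+1}\times_{\A^1}C$, where $t=t_0\cdots t_k$. They are invariant under the torus $\{\prod\lambda_i=1\}$. The stack $\cA$ is smooth of dimension $0$, with $\mathbb G_m^k$-invariant charts $\A^k$. The fibre $\cC_c$ is a point for $c\ne0$. The fibre $\cC_0$ is reduced, with normalization $\cA^2=\cA\times\cA$. We tacitly replace these stacks by large open substacks of finite type.

\smallskip\noindent(H2) The stacks of stable subschemes of $X$ and of $(Y_\pm,D)$ are separated Deligne--Mumford stacks of finite type. In the projective case they are proper over $C\times S$ and $S$ respectively. As moduli of ideal sheaves with trivial determinant, they have derived enhancements $\bH$ and $\bL_\pm$. The map $\bH\to\cC\times S$ is $(-2)$-shifted symplectic. The derived Hilbert scheme $\bM\to S$ of $D$ has a $(-1)$-shifted symplectic form $\omega$. The maps $\bL_\pm\to\bM\times\cA$ have Lagrangian structures $h_\pm$ relative to $\cA\times S$.

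\smallskip\noindent(H3) There is an equivalence
\[
\bH^\dagger:=\bH\times_\cC\cA^2\simeq\coprod_{P_-+P_+-P_D=P}\bL_-^{P_-}\times_{\bM^{P_D}}\bL_+^{P_+}.
\]
We usually treat one splitting at a time and omit the superscripts.

\smallskip
The references take $S$ to be a point. In general, embed $\bar X$ in $\mathrm{Bl}_{\Lambda\times0}(\PP^N\times C)\times S$, with $\Lambda$ linear, so that the exceptional divisor cuts out one component of the central fibre. The Hilbert stacks of $\bar X$ are then closed in constant families, which gives the finiteness statements. The constructions of the forms work over any base; see also \cite{CHS}.

The residues of the volume form on the two sides of $D$ are opposite. We change one sign, so that both $h_\pm$ are null-homotopies of $\omega$. The symplectic form of $\bH^\dagger$ is then $h_+-h_-$. This is the gluing property of transgression \cite{Cal,CHS}. Indeed, all these structures come from applying trace maps to $\ch_2$ of the universal sheaf, and the trace of the union is glued from the traces of its two parts by Mayer--Vietoris.

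\subsection{Square root pullbacks}\label{sec:sqrt}
Let $K$ be a separated Deligne--Mumford stack of finite type. For a perfect complex $\T$ on $K$ of amplitude $[0,2]$, let $\fC(\T)$ be the cone stack of sections of $\T[1]$. We call $\T$ \emph{symmetric} if $\T[1]$ has a nondegenerate symmetric pairing. Then $q(e)=\frac12(e,e)$ is a function on $\fC(\T)$, with zero locus $\fQ(\T)$. On a quasi-projective scheme there is a self-dual resolution
\begin{equation}\label{eq:res}
\T\cong[V\xrightarrow{d}E\xrightarrow{d^\vee}V^\vee],\qquad \fC(\T)=[\ker d^\vee/V],
\end{equation}
with $E$ an orthogonal bundle \cite{OT1,Park1}. Adding an acyclic complex, we may assume $\rk E\ge4$.

An orientation of an orthogonal space $E$ is an orientation of a maximal positive definite real subspace $E_\R$. A maximal isotropic subspace is \emph{positive} if its projection to $E_\R$ preserves orientation. For an isotropic subspace $\Lambda$, the complex orientation of $\Lambda$ identifies the orientations of $E$ with those of $\Lambda^\perp/\Lambda$. The orientations of the spaces $H^1(\T|_x)$ form an \'etale double cover $o$ of $K$. In \eqref{eq:res} it is the orientation cover of $E$. We also write $o$ for the associated local system, and $A_*(K,o)$ for the anti-invariant Chow group of the cover.

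By \cite{OT1,KP} and \cite[App.~A]{Park1}, applied on this cover, there is a map
\[
\sqrt{0^!}:A_k(\fQ(\T))\to A_{k+\frac12\rk\T}(K,o).
\]
It is zero by convention if $\rk\T$ is odd. It commutes with projective pushforwards, smooth pullbacks and Gysin maps. In a resolution, it lifts a cycle to the quadric $Q(E)=\{q=0\}\subset E$ and applies the localized square root Euler class $\sqrt e$. We use two standard reductions.

\smallskip\noindent(R1) There is a projective surjection to $K$ from a quasi-projective scheme, and cycles lift along it. By Jouanolou's trick, this scheme has an affine bundle with affine total space. So an identity between such operations on cycles may be checked for $K$ affine.

\smallskip\noindent(R2) Let $E$ be oriented of rank $2r\ge4$. After pullback to a flag bundle and an affine bundle, $E=\Lambda\oplus\Lambda^\vee$ with $\Lambda$ positive. Then $Q(E)\setminus\Lambda$ is a vector bundle over $\Lambda^\vee\setminus0$. Hence $A_*(Q(E))$ is generated by $[\Lambda|_Z]$ and $[Q(E)|_Z]$, for subvarieties $Z$ of the base. We have
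\begin{equation}\label{eq:gen}
\sqrt e\,[\Lambda|_Z]=[Z],\qquad\sqrt e\,[Q(E)|_Z]=0 .
\end{equation}
The second class vanishes because it comes from $A_{\dim Z+r-1}(Z)=0$. This needs no splitting of $E$.

\smallskip
A \emph{symmetric obstruction theory} on $f:K\to B$ is an obstruction theory whose dual $\T$ is symmetric. It embeds the intrinsic normal cone $\fC_{K/B}$ in $\fC(\T)$. It is \emph{isotropic} if $q$ vanishes on this cone. A $(-2)$-shifted symplectic enhancement of $f$ gives a symmetric obstruction theory. If $B'\to B$ is a map from a pure-dimensional stack and the base change $K'\to B'$ is isotropic, we put
\[
\sqrt{f^!}\,[B']:=\sqrt{0^!}\,[\fC_{K'/B'}]\in A_*(K',o).
\]
This operation has the same three compatibilities \cite{Park1}.

\section{Potentials and family invariants}

\subsection{Potentials}
Let $f:K\to B$ be as above, with $B$ a smooth Artin stack. A \emph{test point} consists of an affine scheme $T$ of finite type, a map $T\to B$, and a lift $T_{\red}\to K$. An \emph{infinitesimal function} on $K/B$ assigns to every test point a function on $T$, naturally in the test point.

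A \emph{chart} consists of a smooth map $B_1\to B$, an \'etale map $K_1\to K\times_BB_1$, and a closed embedding $K_1\subset U$ with $U$ smooth over $B_1$. Here $B_1$, $K_1$ and $U$ are affine schemes. Let $I$ be the ideal of $K_1$ and $\widehat\cO_U$ the $I$-adic completion. Evaluating an infinitesimal function $w$ on the infinitesimal neighbourhoods of $K_1$ gives $w_U\in\widehat\cO_U$.

\begin{definition}
A \emph{potential} for a symmetric obstruction theory is an infinitesimal function $w$ with the following property. In a covering family of charts, $w_U$ lies in $I^2\widehat\cO_U$, and its class in $I^2/I^3$ is the pullback of $q$ to the normal cone $C_{K_1/U}$.
\end{definition}

After any base change on which $w$ vanishes, the obstruction theory is isotropic.

Let $M^\circ_{K/B}\to B\times\A^1_\tau$ be the deformation to the normal cone. It has smooth charts $\operatorname{Spec}\bigoplus_kI^k\tau^{-k}$. So if a regular function $g$ on $B$ lies in $I^2$ in the charts, then
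\begin{equation}\label{eq:tilde}
\tilde g:=g/\tau^2
\end{equation}
is regular on $M^\circ_{K/B}$. Its restriction to the cone is the class of $g$ in $I^2/I^3$.

\begin{lemma}\label{lem:pot}
Every cocycle of degree zero in $\DR(\bK/B)$ defines an infinitesimal function, additively and compatibly with pullbacks. For a $(-2)$-shifted symplectic form, this function is a potential.
\end{lemma}

\begin{proof}
Let $R\to R/I$ be a surjection of finitely generated $\C$-algebras. Resolve $R/I$ by a semi-free $R$-algebra with generators $y_i$ in degree $-1$, generators $z_j$ in degree $-2$, and so on. Write $dy_i=f_i$, $dz_j=\sum a_{ji}y_i$ and $u_i=d_{\mathrm{dR}}y_i$. The de Rham complex relative to $R$ lies in degrees $\le0$, and its degree zero part is $R[u]$. The coboundaries are generated by $f_i+u_i$ and $\sum a_{ji}u_i$. Since $\sum a_{ji}f_i=0$, the unit map gives
\begin{equation}\label{eq:H0}
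H^0(\DR/\Fil^p)=R/I^p .
\end{equation}
On the $k$-th graded piece, this induces $(-1)^k$ times the natural map $\Sym^k(I/I^2)\to I^k/I^{k+1}$.

Applying \eqref{eq:H0} to $T_{\red}\subset T$ with $p\gg0$ defines the infinitesimal function. Now apply it to $K_1\subset U$. A closed 2-form lies in $\Fil^2$. Its underlying 2-form gives the element of $\Sym^2(I/I^2)$ which is the pullback of $q$ to the normal sheaf. This proves the last claim.
\end{proof}

\begin{lemma}\label{lem:germ}
Let $w$ be an infinitesimal function and $x\in K_1$ a closed point. Let $s_a$ be \'etale coordinates on $S$ centred at the image of $x$. If $B=\cC\times S$, the germ of $w_U$ at $x$ is a power series in $t-t(x)$ and the $s_a$. If $B=\cA\times S$ or $\cA^2\times S$, it is a power series in the $s_a$.
\end{lemma}

\begin{proof}
We may take $B_1$ from the charts in (H1). Let $b\in B_1$ be the image of $x$. The Artinian neighbourhoods $T$ of $b$, with the lift $x$, are test points. By naturality the germ is pulled back from $\widehat\cO_{B_1,b}$.

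A vector field of the torus action gives a map $T\times\operatorname{Spec}\C[\varepsilon]\to B_1$. In $B$ this map is isomorphic to the one constant in $\varepsilon$, by an isomorphism which is trivial at the closed point. So these vector fields annihilate the germ. They are $t_i\partial_i-t_j\partial_j$ for $\cC$, and $t_i\partial_i$ for $\cA$. Their common kernels are as stated.
\end{proof}

\subsection{Reduced obstruction theories}
Let $\bK\to B\times S$ be $(-2)$-shifted symplectic, with tangent complex $\T$ and potential $w$. The Kodaira--Spencer map $\kappa:T_S[-1]\to\T$ has cone $\T_{\bK/B}$. Put $G=(\kappa,\kappa)$, and let $K^\circ$ be the open substack where $G$ is nondegenerate. On $K^\circ$ there is an orthogonal splitting
\begin{equation}\label{eq:split}
\T=\T^{\red}\oplus T_S[-1],\qquad\T^{\red}\cong\T_{\bK/B}.
\end{equation}
So $\T^{\red}$ is a symmetric obstruction theory on $K^\circ\to B$.

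Choose \'etale coordinates $s_a$ on $S$. A test point can be translated in $S$ by nilpotent functions. This defines infinitesimal functions $\partial_aw$. Taylor's formula holds for such translations, because it holds on germs.

\begin{prop}\label{prop:red}
\begin{enumerate}
\item In a chart, $\partial_aw$ lies in $I$, with class $\ell_a:=(\kappa(\partial_a),-)$ in $I/I^2$. Moreover $\partial_a\partial_bw\equiv G_{ab}$ modulo $I$.
\item The obstruction theory $\T^{\red}$ has a potential $w^{\red}$. Its germs are the critical values of the germs of $w$ in the variables $s_a$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Lift $\partial_a$ to a vector field on $U$ relative to $B$. It gives a section $I/I^2\to\cO_{K_1}$ of the normal sheaf, whose image in $\fC(\T)$ is $\kappa(\partial_a)$. This fixes our sign for $\kappa$. By the proof of Lemma~\ref{lem:pot}, we have $w_U\equiv\frac12\sum q_{ij}f_if_j$ modulo $I^3$, where $f_i\in I$ and the same expression represents $q$ on the normal sheaf. Differentiating once and twice gives the claims.

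(2) Take a test point $T$ of $K^\circ/B$. By (1) and Hensel's lemma, $T_{\red}\to S$ has a unique extension to $T$ on which all $\partial_aw$ vanish. Define $w^{\red}$ to be the value of $w$ there. In a chart, this extension is the translate by $-\sum_bG^{ab}\partial_bw$ modulo $I^2$. Taylor's formula gives
\[
w^{\red}\equiv w-\tfrac12\sum G^{ab}\,\partial_aw\,\partial_bw\pmod{I^3}.
\]
Its class in $I^2/I^3$ is $q-\frac12\sum G^{ab}\ell_a\ell_b$. By \eqref{eq:split}, this is the quadratic function of $\T^{\red}$.
\end{proof}

We apply this to $\bH\to\cC\times S$. Put $\cH:=H^\circ$ and $\cH^\dagger:=\cH\times_\cC\cA^2$.

\begin{remark}\label{rmk:fibres}
Fix $c\in C$. By Lemma~\ref{lem:germ} and Proposition~\ref{prop:red}, the germs of the $\partial_aw$ at a point of $\cH_c$ restrict to formal coordinates on $S$, and they vanish on $\cH_c$. So each connected component of $\cH_c$ lies scheme-theoretically over one point $s\in S$, and $G$ is constant on it. The same holds for $\cH^\dagger$.

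Suppose $X_{c,s}$ is smooth and projective, and let $\gamma$ be the surface class. By \cite[\S4]{BKP}, $G$ is a nonzero multiple of the pullback of the form $\int\iota_{\xi_1}\iota_{\xi_2}\gamma\cup\mathrm{vol}$ on $H^1(T_{X_{c,s}})$. If $T_sS$ is a maximal nondegenerate subspace for this form, $\T^{\red}$ is the reduced obstruction theory defined there.
\end{remark}

\subsection{Family invariants}

\begin{lemma}\label{lem:kill}
Let $q^!$ be the Gysin map of the principal divisor $\fQ(\T)\subset\fC(\T)$. Then $\sqrt{0^!}\,q^!\xi=0$ for every cycle $\xi$ on $\fC(\T)$.
\end{lemma}

\begin{proof}
By (R1) we may use a resolution \eqref{eq:res}. The lift of $\xi$ is rationally equivalent in $E$ to a combination of cycles $[E|_Z]$. The map $q^!$ sends these to $[Q(E)|_Z]$. Now apply \eqref{eq:gen}.
\end{proof}

\begin{theorem}\label{thm:family}
For every $c\in C$, the reduced obstruction theory of $\cH_c\to\cC_c$ is isotropic. It therefore defines $[\cH_c]^{\red}:=\sqrt{0^!}\,[\fC_{\cH_c/\cC_c}]$. There is a class $[\cH]^{\red}\in A_*(\cH,o)$ with $i_c^![\cH]^{\red}=[\cH_c]^{\red}$ for all $c$.
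\end{theorem}

\begin{proof}
Write $w=w^{\red}$. By Lemma~\ref{lem:germ}, its germ at $x$ is a series in $t-t(x)$. It has no constant term, since $w_U\in I^2\widehat\cO_U$. So $w$ vanishes on every fibre, and the first claim follows.

Let $m(x)\in\{1,2,\dots,\infty\}$ be the order of the germ. Then $w_U$ and $(t-t(x))^{m(x)}$ generate the same ideal in the completed local ring at $x$, where an infinite power means zero. By faithful flatness, the same holds on a neighbourhood of $x$ in $\operatorname{Spec}\widehat\cO_U$. If $m(x)$ is finite, it follows that $(t-t(x))^{m(x)}\in I^2$ near $x$, so $t$ is constant on $\cH_{\red}$ near $x$. In both cases $m$ is constant near $x$. We now treat each connected component $f:K\to\cC$ of $\cH$ separately.

If $m=\infty$, the obstruction theory is isotropic. Put $[K]^{\red}=\sqrt{f^!}[\cC]$ and use the compatibility with Gysin maps.

If $m<\infty$, put $[K]^{\red}=0$. Then $K$ is supported over one point $c$, and we must show that $[K_c]^{\red}=0$. Shrink $C$ so that $g=(t-t(c))^m$ vanishes only at $c$. The function $\tilde g$ of \eqref{eq:tilde} is regular on $M^\circ=M^\circ_{K/\cC}$. On the cone it generates the same ideal as $q$. Its divisor is $m[M^\circ_{K_c/\cC_c}]$ plus a cycle supported on $\{\tau=0\}$. Gysin maps of principal divisors commute, so
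\[
m\,[\fC_{K_c/\cC_c}]=\tau^!\,\tilde g^!\,[M^\circ]=\tilde g^!\,\tau^!\,[M^\circ]=q^!\,[\fC_{K/\cC}]\quad\text{in }A_*(\fQ(\T^{\red})).
\]
By Lemma~\ref{lem:kill}, $m[K_c]^{\red}$ vanishes in $A_*(K,o)=A_*(K_c,o)$.
\end{proof}

\section{Lagrangian covers of the boundary Hilbert scheme}

\begin{definition}
A \emph{Lagrangian cover} of $\bM$ consists of
\begin{itemize}
\item a smooth surjection $\rho:\bM'\to\bM$ of some relative dimension $d$;
\item a closed embedding of $\bM'$ in a smooth quasi-projective $S$-scheme $W$;
\item a Lagrangian structure $h$ on $\bM'\to\bM\times_SW$, relative to $W$.
\end{itemize}
\end{definition}

Since $\bM$ is quasi-smooth over $S$, we have $\T_{\bM'/W}=N[-1]$ for a vector bundle $N$. Nondegeneracy of $h$ means that
\begin{equation}\label{eq:lag}
N[-1]\to\rho^*\T_{\bM/S}\to N^\vee
\end{equation}
is an exact triangle.

Suppose $S$ is a point. By the Darboux theorem \cite{BBJ}, $\omega$ locally has a primitive in $\DR(\bM)$ whose function part vanishes on $M_{\red}$. The complex $\DR$ computes singular cohomology \cite{Goo,Bh}. So it has no negative cohomology, and its $H^0$ consists of locally constant functions. Such primitives are therefore unique up to contractible choice, and they glue to a primitive $\theta$ on $\bM$.

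By Lemma~\ref{lem:pot}, the cocycle $\theta-h$ in $\DR(\bM'/W)$ defines a formal function on $W$ along $M'$. It vanishes on $M'_{\red}$. If it comes from a regular function $\phi$ on $W$, we say that the cover \emph{has potential} $\phi$. For example, the identity map of $\mathbf{Crit}(\phi)\subset W$ is a cover with potential $\pm\phi$, if $\phi$ vanishes on the reduced critical locus.

\begin{theorem}\label{thm:cover}
For every $e\ge1$ there is a Lagrangian cover with $W$ affine and with the following properties.
\begin{enumerate}
\item Let $K\to M$ be a map from a Deligne--Mumford stack of finite type, and let $\dim K-k\le e$. Then $\rho^*:A_k(K)\to A_{k+d}(K\times_MM')$ has a natural left inverse $\epsilon$.
\item If $S$ is a point, the cover has a potential $\phi$.
\item If $S$ is a point, $M$ is projective and $e\ge\dim M$, there is a class $\eta\in H^{2d}_c(M')$ of degree one on every fibre of $\rho$.
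\end{enumerate}
\end{theorem}

Applying (1) to double covers gives the same statement for twisted Chow groups.

\begin{proof}
\emph{Step 1: An ambient space.} The derived scheme $\bM$ is open in the derived Hilbert scheme of the closure of $D$ in $\bar X$. The inverse determinant of cohomology of a high twist of the universal ideal sheaf is a line bundle there, and it is ample on the truncation. Sections of a high power lift from the truncation, by Serre vanishing for the finitely many relevant homotopy sheaves. So $\bM$ is closed in an open subset $W_0$ of a projective space over $S$.

Let $W_1\to W_0$ be an affine bundle with $W_1$ affine, and put $\bM_1=\bM\times_{W_0}W_1$. On $M_1$ we have
\[
\T_{\bM/S}=[T_0\xrightarrow{a}N_0],
\]
where $T_0=T_{W_0/S}$ and $N_0$ is the normal bundle of $\bM$ in $W_0$. As $M_1$ is affine, the underlying 2-form of $\omega$ is represented by a pairing $b:T_0\otimes N_0\to\cO$. Nondegeneracy gives an exact sequence of vector bundles
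\begin{equation}\label{eq:nondeg}
0\to T_0\xrightarrow{(a,b)}N_0\oplus N_0^\vee\to T_0^\vee\to0 .
\end{equation}

Let $J$ be the tautological bundle on $\Gr=\Gr(e,2e)$. Choose a surjection $\cO^l\to N_0^\vee$ on $M_1$, and let $\Sigma=\Sym^2(\cO^l\oplus J^\vee)$, a bundle on $\Gr$. Put
\[
\bM_2=\bM_1\times\Tot(\Sigma)\ \subset\ W_2=W_1\times\Tot(\Sigma\oplus J).
\]
The normal bundle is $N=N_0\oplus J$. Put $T=T_0\oplus J$. Extend $a$ by the identity of $J$, and $b$ by zero. Then $\T_{\bM/S}=[T\to N]$ on $M_2$, and $\T_{\bM_2/W_2}\to\T_{\bM/S}$ is the inclusion of $N[-1]$. The tautological section of $\Sigma$ gives a symmetric form $\sigma$ on $N$. Let $Z\subset M_2$ be the locus where
\[
\beta:T\to N^\vee,\qquad\beta(v)=b(v,-)+\sigma(av,-),
\]
is not invertible. Let $W\to W_2\setminus Z$ be an affine bundle with $W$ affine, and put $\bM'=\bM_2\times_{W_2}W$. The map $\rho:\bM'\to\bM$ is smooth. Its surjectivity will follow from (1), applied to points.

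\emph{Step 2: The Lagrangian structure.} The $p$-th graded piece of $\DR(\bM'/W)$ is $R\Gamma(\bM',\Sym^pN^\vee)$. It lies in degrees $\le0$, because $\bM'$ is affine. Hence $H^1(\Fil^p)=0$ for all $p$.

Up to homotopy, the null-homotopies of the underlying 2-form of $\omega$ relative to $W$ are a torsor under $H^0(M',\Sym^2N^\vee)$. In particular they can be specified on the truncation. There $b$ restricts to zero on $N[-1]$, so $\sigma$ is such a null-homotopy. It induces the map $\beta:T\to N^\vee$, which is invertible. So \eqref{eq:lag} is exact. Since $H^1(\Fil^3)=0$, this null-homotopy lifts to a Lagrangian structure $h$.

Now let $S$ be a point, and let $I$ be the ideal of $M'$ in $W$. Choose a regular function $\phi$ which agrees with the formal function of $\theta-h$ modulo $I^3$. The map $H^0(\Fil^3)\to I^3\widehat\cO_W$ is onto on graded pieces, so it is onto by completeness. We can therefore change $h$ within $\Fil^3$ so that the formal function is $\phi$. This proves (2).

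\emph{Step 3: Cycles on the degeneracy locus.} Let $\widetilde Z\subset\PP(T)$ be the zero locus of the section of $N^\vee(1)$ given by $\beta$. It maps onto $Z$. Over a fixed point of $M_1\times\Gr$ and a fixed line $[v]$, the equation $\beta(v)=0$ is affine-linear in $\sigma$. If $av=0$ it has no solution, by \eqref{eq:nondeg}. If $av\ne0$ its linear part is surjective. So $\widetilde Z$ is cut out transversally, and it is an affine bundle over an open subset of the projective bundle of $T$ over $M_1\times\Gr$. This remains true after base change to $K$, which we indicate by a subscript.

Hence $A_*(\widetilde Z_K)$ is generated by restrictions of classes $\zeta^i\cap\alpha$, where $\zeta=c_1(\cO(1))$ and $\alpha\in A_*(M_{2,K})$. Such a class pushes forward to
\[
p_*\big(\zeta^i\,c_{\mathrm{top}}(N^\vee(1))\cap p^*\alpha\big)=c_{i+1}(N^\vee-T)\cap\alpha ,
\]
where $p:\PP(T)\to M_2$ is the projection. By excision and homotopy invariance, $A_*(M'_K)$ is, up to a shift, the quotient of $A_*(K)\otimes A^*(\Gr)$ by the images of the operators $c_i(N^\vee-T)$ with $i\ge1$.

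\emph{Step 4: The left inverse.} The degree relevant to (1) is $\bigoplus_{i\le e}A_{k+i}(K)\otimes A^i(\Gr)$. In degrees at most $e$, the ring $A^*(\Gr)$ is freely generated by the $\ch_i(J)$. So we may define $\epsilon$ by the substitution
\[
\ch_i(J)\longmapsto\tfrac12\ch_i(N_0^\vee-T_0),\qquad i\ge1 .
\]
By \eqref{eq:nondeg}, $\ch_i(N_0^\vee-T_0)=0$ for even $i$. Therefore
\[
\ch_i(N^\vee-T)=\ch_i(N_0^\vee-T_0)+((-1)^i-1)\ch_i(J)\longmapsto0\qquad\text{for all }i\ge1 .
\]
So $\epsilon$ kills the relations of Step 3 and descends to $A_{k+d}(M'_K)$. Clearly $\epsilon\rho^*=\mathrm{id}$, which proves (1).

For (3), replace $A_k(-)$ by the lowest weight part $W_{-2k}H^{\BM}_{2k}(-)$. Like the Chow group, it is right exact for excision and surjective for proper surjections \cite[\S7]{Jan}. It is also homotopy invariant and satisfies the projective and Grassmann bundle formulae. So Steps 3 and 4 apply, and $\rho^*:H_0(M)\to H^{\BM}_{2d}(M')$ is injective. Let $\eta$ be a linear form on the target which extends the degree map.
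\end{proof}

\section{Relative invariants and degeneration formulae}

\subsection{Relative invariants}\label{sec:rel}
Fix a Lagrangian cover and put $\bL'_\pm=\bL_\pm\times_{\bM}\bM'$. This is a Lagrangian intersection relative to $W\times\cA$. So by \cite[Thm.~2.9]{PTVV},
\[
r_\pm:\bL'_\pm\to W\times\cA
\]
is $(-2)$-shifted symplectic, with form $\pm(h_\pm-h)$. The \emph{relative invariant} of $(Y_\pm,D)$ is the operation $\sqrt{r_\pm^!}$.

Suppose $S$ is a point and the cover has potential $\phi$. Write
\begin{equation}\label{eq:decomp}
h_\pm-h=(h_\pm-\theta)+(\theta-h).
\end{equation}
The first term defines an infinitesimal function $w_\pm$ on $L_\pm/\cA$, and the potential of $r_\pm$ is $\pm(w_\pm+\phi)$. The germs of $w_\pm$ are constant by Lemma~\ref{lem:germ}. They are zero, because $\phi$ and the potential both vanish at closed points. So $r_\pm$ has potential $\pm\phi$. In particular $\sqrt{r_\pm^!}$ is defined on $A_*(Z(\phi)\times\cA)$, for surfaces as well as for curves.

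\subsection{Comparison of symmetric complexes}
The next lemma plays the role of Park's functoriality theorem \cite{Park1}. We prove it directly, so that no resolution property is required of our stacks.

\begin{lemma}\label{lem:comp}
Let $\T_1\leftarrow\DD\to\T_2$ be maps of perfect complexes on $K$, with $\T_1$ and $\T_2$ symmetric. Assume that the two pairings have the same pullback to $\DD$. Assume also that
\[
\operatorname{cone}(\DD\to\T_1)=N',\qquad\operatorname{fib}(\DD\to\T_2)=N[-2],
\]
for vector bundles $N$ and $N'$ of equal rank. Then the orientation covers of $\T_1$ and $\T_2$ are canonically isomorphic. The map $p:\fC(\DD)\to\fC(\T_1)$ is smooth, the map $\iota:\fC(\DD)\to\fC(\T_2)$ is a closed embedding, and
\[
\sqrt{0^!}\,\xi=\sqrt{0^!}\,\iota_*p^*\xi\qquad\text{for every cycle $\xi$ on }\fQ(\T_1).
\]
\end{lemma}

\begin{proof}
First let $K$ be affine, and resolve $\T_1$ as in \eqref{eq:res}. After adding an acyclic self-dual complex, the map $\T_1\to N'$ is given by a surjection $V\to N'$. Let $V_0$ be its kernel. Then
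\[
\DD=[V_0\to E\to V^\vee]\ \subset\ \T_2=[V_0\to E\oplus N\xrightarrow{(d^\vee,\nu)}V^\vee]
\]
for some map $\nu$. Represent the pairing of $\T_2$ by a symmetric chain map. Its restriction to $\DD$ is homotopic to the standard pairing. The homotopy extends to $\T_2$, so we may assume that the restriction is standard. Replacing $N$ by $E^\perp$, we may also assume that $E\oplus N$ is an orthogonal sum. The form $\gamma$ on $N$ may be degenerate.

For $v\in V_0$ and $y\in N$, compatibility with the differential gives $\langle v,\nu y\rangle=(dv,y)=0$. So $\nu^\vee$ factors through a map $V/V_0\to N^\vee$. We claim that this map is invertible. Work at a point, and use the quasi-isomorphism
\[
\T_2\to\T_2^\vee[-2]=[V\xrightarrow{(d,\nu^\vee)}E\oplus N^\vee\to V_0^\vee].
\]
Suppose $\nu^\vee v=0$. The cocycle $(dv,0)$ of $\T_2$ maps to the coboundary of $v$. So $dv=dv_0$ for some $v_0\in V_0$. Then $v-v_0$ is a cocycle of degree zero in the target, so it lies in $V_0$. Thus the map is injective, and the claim follows from the equality of ranks.

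Choose $\psi:N\to V$ with $\langle\psi y,\nu y'\rangle=-\frac12\gamma(y,y')$. Define a chain map
\[
\T_2\to[V_0\to E\to V_0^\vee]
\]
by the identity in degree $0$, by $(x,y)\mapsto x+d\psi y$ in degree $1$, and by restriction in degree $2$. It is surjective with kernel $[N\xrightarrow{\nu}(V/V_0)^\vee]$, so it is a quasi-isomorphism. The pullback of the standard pairing differs from the pairing of $\T_2$ only on $E\oplus N$, where the difference is
\[
\langle\psi y,\,d^\vee x'+\nu y'\rangle+\langle\psi y',\,d^\vee x+\nu y\rangle .
\]
This is the coboundary of the pairing $((x,y),\lambda)\mapsto\langle\psi y,\lambda\rangle$. So $[V_0\to E\to V_0^\vee]$ is a self-dual resolution of $\T_2$, and $\DD$ maps to it by the obvious projection.

The statements about $p$ and $\iota$ are now clear. Both orientation covers are identified with that of $E$. At a point, this identification is isotropic reduction: $H^1(\DD)$ is a coisotropic subspace of $H^1(\T_2)$, with reduction $H^1(\T_1)$. So it is independent of all choices, and it glues over any $K$. Finally, $\xi$ and $\iota_*p^*\xi$ lift to the same cycle on $Q(E)$. This proves the formula for affine $K$, and (R1) gives it in general.
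\end{proof}

We apply the lemma as follows. Put $B=\cA^2$ and
\[
\bH'=\bH^\dagger\times_{\bM}\bM'=\bL'_-\times_{\bM'}\bL'_+,\qquad\bF=\bL'_-\times_W\bL'_+ .
\]
These have the same truncation $H'$, because $M'\to W$ is a closed embedding.

\begin{lemma}\label{lem:corr}
The maps
\begin{equation}\label{eq:corr}
\rho^*\T_{\bH^\dagger/B\times S}\longleftarrow\T_{\bH'/B\times W}\longrightarrow\T_{\bF/B\times W}=\T_{r_-}\oplus\T_{r_+}
\end{equation}
satisfy the hypotheses of Lemma~\ref{lem:comp}. Moreover $\fC_{H'/B\times W}=p^{-1}(\rho^*\fC_{H^\dagger/B\times S})$.
\end{lemma}

\begin{proof}
On $\bH'$, relative to $B\times W$, we have $(h-h_-)+(h_+-h)=h_+-h_-$. So the pairings agree. The map $\bH'\to\bH^\dagger\times_SW$ is a base change of $\bM'\to\bM\times_SW$. Hence the left arrow has cone $N^\vee$, by \eqref{eq:lag}. The map $\bH'\to\bF$ is a base change of the diagonal of $\bM'\to W$. Hence the right arrow has fibre $N[-2]$.

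For the cones, factor the left arrow through $\T_{\bH'/B\times S}$. The maps $W\to S$ and $\rho$ are smooth. So, as in \cite[Prop.~3.14]{BF}, the maps
\[
\fC_{H'/B\times W}\to\fC_{H'/B\times S}\to\rho^*\fC_{H^\dagger/B\times S}
\]
are torsors under $T_{W/S}$ and under the classifying stack of $T_\rho$ respectively. The ambient cone stacks are compatible torsors under the same groups. So the resulting squares are Cartesian.
\end{proof}

\subsection{Degeneration formulae}
Let $\Xi$ be a connected component of $\cH^\dagger$, and put $\Xi'=\Xi\times_MM'$. The reduced obstruction theory of $\Xi\to B$ is isotropic, by Theorem~\ref{thm:family} and base change. Put $[\Xi]^{\red}=\sqrt{0^!}[\fC_{\Xi/B}]$. Let $s$ and $G$ be as in Remark~\ref{rmk:fibres}. Recall that $j:\{s\}\to S$ has the symmetric obstruction theory $(T_sS[-1],-G)$.

\begin{theorem}\label{thm:main}
We have $i_c^![\cH]^{\red}=[\cH_c]^{\red}$ for $c\ne0$, and $i_0^![\cH]^{\red}=n_*\sum_\Xi[\Xi]^{\red}$. For every Lagrangian cover, the base change of $r_-\times r_+\times j$ along $\Delta:W\to W\times W\times S$ is isotropic on its open substack $\Xi'$, and
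\begin{equation}\label{eq:main}
\rho^*[\Xi]^{\red}=\sqrt{(r_-\times r_+\times j)^!}\,[\Delta(W)\times\cA^2]\,\Big|_{\Xi'}\quad\text{in }A_*(\Xi',o).
\end{equation}
For the cover of Theorem~\ref{thm:cover} with $e\ge\dim\Xi-\frac12\rk\T^{\red}$, applying $\epsilon$ to the right side gives $[\Xi]^{\red}$.
\end{theorem}

\begin{proof}
The first equality is Theorem~\ref{thm:family}. The normalization $\cA^2\to\cC_0$ is finite and sends $[\cA^2]$ to $[\cC_0]$. So the second follows from Theorem~\ref{thm:family} and the compatibility with pushforward.

Write $\Theta=(T_sS,G)$ and $\overline\Theta=(T_sS,-G)$. The derived fibre $\bH^\dagger\times_S\{s\}$ gives the map $\Xi\to B\times S$ the symmetric obstruction theory
\[
\T_1=\T_{\bH^\dagger/B\times S}\oplus\overline\Theta[-1]=\T^{\red}\oplus(\Theta\oplus\overline\Theta)[-1].
\]
Take coordinates $s_a$ centred at $s$. In a chart they lie in $I$, and their classes $v_a\in I/I^2$ are the coordinates of the cone in $\overline\Theta$. The germs of $w$ are series in the $s_a$, so $\partial_aw\equiv\sum G_{ab}s_b$ modulo $I^2$. By Proposition~\ref{prop:red}(1), $\ell_a=\sum G_{ab}v_b$ on the cone. This says that the components in $\Theta$ and $\overline\Theta$ agree. Also, $\fC_{\Xi/B\times S}$ is the preimage of $\fC_{\Xi/B}$ under the projection \eqref{eq:split}, as in the proof of Lemma~\ref{lem:corr}. Therefore
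\[
\fC_{\Xi/B\times S}=\fC_{\Xi/B}\times\Lambda_\Theta\ \subset\ \fC(\T_1),
\]
where $\Lambda_\Theta\subset\Theta\oplus\overline\Theta$ is the diagonal. It is maximal isotropic, and we orient $\Theta\oplus\overline\Theta$ so that it is positive. In particular the cone is isotropic.

Taking the product with $\Lambda_\Theta$ does not change $\sqrt{0^!}$. By (R1) and (R2) this can be checked on the generators in \eqref{eq:gen}. The first gives $[Z]$ on both sides, and the second gives zero for dimension reasons. So $\sqrt{0^!}[\fC_{\Xi/B\times S}]=[\Xi]^{\red}$.

Now add $\overline\Theta[-1]$ to the three terms of \eqref{eq:corr}. The left term becomes $\rho^*\T_1$, and the right term becomes the obstruction theory of $r_-\times r_+\times j$. Lemmas~\ref{lem:comp} and~\ref{lem:corr} give the isotropy and \eqref{eq:main}. The last claim is Theorem~\ref{thm:cover}(1).
\end{proof}

\begin{remark}
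If $S$ is a point and the cover has potential $\phi$, then $r_-\times r_+$ has potential $(-\phi)\boxplus\phi$. So \eqref{eq:main} pushes forward to an identity on $L'_-\times L'_+$, with the diagonal regarded as a cycle on $Z((-\phi)\boxplus\phi)$. This is the shape of the formula in \cite{CZZ}. No automorphism reversing $\phi$ is needed, because the two sides already carry opposite signs.

If a torus acts on the family and the cover, preserving the forms, the same proofs apply to the finite approximations of the Borel construction. They give the formula in equivariant Chow groups.
\end{remark}

\section{The numerical formula}\label{sec:num}

We use sheaves of $\Q$-vector spaces on the underlying topological stacks, with their six operations \cite[Lecture~VII and Appendix to Lecture~IV]{Sch}. For a closed substack $Z$, we write $\Q_Z$ for its constant sheaf extended by zero.

\subsection{Specialization on a half-space}
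For a symmetric complex $\T$ on $K$, put $\fC(\T)^+=\{\re q\ge0\}$. Let $\pi$ denote the projections to $K$.

\begin{lemma}\label{lem:thom}
There is a canonical isomorphism $\pi_!\Q_{\fC(\T)^+}\cong o[\rk\T]$, compatible with base change and direct sums. The induced isomorphism $H^{\BM}_*(\fC(\T)^+)\cong H^{\BM}_{*+\rk\T}(K,o)$ sends the class of a cycle $\xi$ on $\fQ(\T)$ to the class of $\sqrt{0^!}\xi$.
\end{lemma}

\begin{proof}
Use a local resolution \eqref{eq:res}. The projection $E^+\to E_\R$ is proper, and its fibres are balls. So $\pi_!\Q_{E^+}=o[-\rk E]$. At a point, write $\ker d^\vee=dV\oplus E'$ with $E'\cong H^1(\T)$. The inclusions of $dV\oplus E'_\R$ in $(\ker d^\vee)^+$ and in $E^+$ are proper homotopy equivalences. So restriction from $E^+$ to $(\ker d^\vee)^+$ is an isomorphism on $\pi_!\Q$. Dividing by $V$ shifts this complex by $2\rk V$. The resulting local isomorphisms are intrinsic on stalks, so they glue. Compatibility with base change and direct sums can also be checked on stalks.

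For the last claim we may assume that $o$ is trivialized. If the rank is even, (R1) and (R2) reduce us to the cycles in \eqref{eq:gen}. The cycle $[\Lambda|_Z]$ goes to $[Z]$, because $\Lambda$ is positive. The cycle $[Q(E)|_Z]$ goes to zero for dimension reasons. If the rank is odd, the scalar $-1$ changes the sign of the isomorphism. It also fixes the class of $\xi$, because the connected group $\C^*$ acts on $\fQ(\T)$. So the image of $\xi$ is zero.
\end{proof}

Let $B$ be a smooth stack of dimension zero, and $W$ a smooth variety with a function $\phi$. Suppose that $K\to W\times B$ has a symmetric obstruction theory with potential $\phi$. Let $r:K\to W$ be the projection, and put $W^+=\{\re\phi\ge0\}$. With $\tilde\phi$ as in \eqref{eq:tilde}, consider the closed substack
\[
\cM_K=\{\tau\in[0,1],\ \re\tilde\phi\ge0\}\ \subset\ M^\circ_{K/W\times B}.
\]
Its fibre $\cM_{K,0}$ over $\tau=0$ is closed in $\fC(\T)^+$. The complement of this fibre is $W^+\times B\times(0,1]$, and $H_c^*((0,1])=0$. Write $u$ for the projections to $W$. Restriction to closed substacks gives
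\[
r_!\,o[\rk\T]\cong u_!\Q_{\fC(\T)^+}\to u_!\Q_{\cM_{K,0}}\xleftarrow{\ \sim\ }u_!\Q_{\cM_K}\to\Q_{W^+}\otimes R\Gamma_c(B,\Q)\to\Q_{W^+}.
\]
The last two arrows are restriction to $\tau=1$ and integration over $B$. We denote the composite by $\mu_K$.

\begin{lemma}\label{lem:mu}
Let $K_\pm\to W\times B_\pm$ have potentials $\pm\phi$. Let $K=K_-\times K_+$, over $W\times W$, and let $F=K_-\times_WK_+$, over $W$. Put
\[
W^\pm=\{\pm\re\phi\ge0\},\qquad\Omega=\{(x,y):\re\phi(y)\ge\re\phi(x)\},
\]
so that $\mu_K$ takes values in $\Q_\Omega$.
\begin{enumerate}
\item The composite of $\mu_K$ with $\Q_\Omega\to\Q_{W^-\times W^+}$ is $\mu_{K_-}\boxtimes\mu_{K_+}$.
\item The composite of $\mu_K$ with $\Q_\Omega\to\Q_{\Delta(W)}$ is restriction to $F$ followed by $\mu_F$.
\item As an element of $H_*^{\BM}(F,o)$, the map $\mu_F$ is the class of $\sqrt{0^!}\,[\fC_{F/W\times B_-\times B_+}]$.
\end{enumerate}
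\end{lemma}

\begin{proof}
(1) Deformation spaces are flat over $\A^1$. So the deformation space of $K$ is the fibre product over $\A^1$ of those of $K_\pm$. Hence $\mathcal N=\cM_{K_-}\times_{[0,1]}\cM_{K_+}$ is closed both in $\cM_K$ and in $\cM_{K_-}\times\cM_{K_+}$. Restriction from $\mathcal N$ to its fibre over $0$ is again an isomorphism on $u_!\Q$. Restriction maps commute with each other, and Lemma~\ref{lem:thom} is compatible with direct sums. So both morphisms equal the one defined in the same way by $\mathcal N$.

(2) The potential of $F$ is zero, and $\cM_F$ is closed in $\cM_K$. Again the claim is the commutativity of restriction maps.

(3) Here $\cM_F=\tau^{-1}[0,1]$. The fundamental classes of its fibres over $0$ and $1$ agree in $H_*^{\BM}(\cM_F)$. Indeed, both are the cap product of the fundamental class of the deformation space with the generator of $H^2_{[0,1]}(\C)$. Now apply Lemma~\ref{lem:thom}.
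\end{proof}

\subsection{Reduced relative invariants}\label{sec:redrel}
From now on $X\to C\times S$ is projective and $S=S_-\times S_+$. We assume that $D=D_0\times S$ and that $(Y_\pm,D)$ is pulled back from $S_\pm$. After rescaling, the volume form of $D$ is constant. We now write $\bM$ for the derived Hilbert scheme of $D_0$, and regard $\bL_\pm$ as a stack over $\cA\times S_\pm$. Fix a cover of $\bM$ with a potential $\phi$ and a class $\eta$, as in Theorem~\ref{thm:cover}.

By \eqref{eq:decomp}, the map $\bL'_\pm\to W\times\cA\times S_\pm$ has potential $\pm(\phi+w_\pm)$. By Lemma~\ref{lem:germ}, the germs of $w_\pm$ are series on $S_\pm$. Let $L_\pm^\circ\subset L_\pm$ be the open substack where their Hessian is nondegenerate. As in Remark~\ref{rmk:fibres}, it lies over finitely many points of $S_\pm$. The Hessian is locally constant on each fibre over $S_\pm$, so $L^\circ_\pm$ is proper.

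Put $K_\pm=L_\pm^\circ\times_MM'$. The germs of $w_\pm$ are critical at their centres, with value zero. So by Proposition~\ref{prop:red}, the reduced obstruction theory of $K_\pm\to W\times\cA$ has potential $\pm\phi$. The potential of $\bH^\dagger$ is $w_+-w_-$, and hence
\[
\cH^\dagger=L_-^\circ\times_ML_+^\circ,\qquad F:=K_-\times_WK_+=\cH^\dagger\times_MM'.
\]
The maps \eqref{eq:corr}, formed for the cover $\bM'\times S\subset W\times S$, commute with the Kodaira--Spencer maps. On $F$ we can therefore split off the nondegenerate summand $T_S[-1]$ from all three terms. What remains still satisfies the hypotheses of Lemma~\ref{lem:comp}, and the cones correspond as in Lemma~\ref{lem:corr}. This gives
\begin{equation}\label{eq:splitglue}
\rho^*o_{\cH^\dagger}\cong o_{K_-}\otimes o_{K_+},\qquad\rho^*[\cH^\dagger]^{\red}=\sqrt{0^!}\,[\fC_{F/W\times\cA^2}],
\end{equation}
where $F$ carries the sum of the two reduced obstruction theories.

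\begin{definition}
\emph{Compatible orientations} consist of an orientation of $\cH$ and the following data for each splitting: a local system $\lambda$ on $M'$ associated with a double cover, and isomorphisms of $o_{K_\pm}$ with the pullbacks of that cover. Under \eqref{eq:splitglue}, they must induce the given orientation on $F$.
\end{definition}

Let $i:M'\to W$ be the inclusion, and put
\[
\mathsf V^\pm=H^*(M',\lambda\otimes i^!\Q_{W^\pm}).
\]
The complex $i^!\Q_{W^\pm}$ is Verdier dual to the restriction of a vanishing cycle complex. So these spaces are finite-dimensional. The maps $K_\pm\to M'$ are proper, so $\mu_{K_\pm}$ induces the \emph{reduced relative invariants}
\[
\mathsf Z_\pm:H^*(L_\pm^\circ)\to H^*(K_\pm)\to\mathsf V^\pm .
\]

We use the Thom--Sebastiani theorem \cite{Mas} in its Verdier dual form. It says that the restriction $\Q_\Omega\to\Q_{W^-\times W^+}$ becomes an isomorphism after $!$-restriction to $Z(\phi)\times Z(\phi)$. Hence it does so after applying $(i\times i)^!$. We obtain a morphism
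\begin{equation}\label{eq:TS}
i^!\Q_{W^-}\boxtimes i^!\Q_{W^+}\to(i\times i)^!\Q_{W^-\times W^+}\xleftarrow{\ \sim\ }(i\times i)^!\Q_\Omega\to\Delta_*i^!\Q_W .
\end{equation}
It induces a map $\mathsf V^-\otimes\mathsf V^+\to H_*^{\BM}(M')$. Evaluating $\eta$ on the result defines the pairing $\langle-,-\rangle$.

\subsection{The formula}
If $S$ is a point, $\cH$ is proper over $C$. In general, $\det G$ descends to the Stein factorization of the proper map $H\to C\times S$. So $\cH$ is the preimage of an open subscheme of that factorization. By Remark~\ref{rmk:fibres}, this subscheme is quasi-finite over $C$. After replacing $C$ by a connected \'etale neighbourhood of $0$, it is the disjoint union of a finite $C$-scheme and a scheme with empty fibre over $0$. We discard the second part. Then $\cH$ is proper over $C$, and $\cH_0$ is unchanged.

\begin{theorem}\label{thm:num}
In the situation of \S\ref{sec:redrel}, suppose that compatible orientations are given. Let $\alpha\in H^*(\cH)$. Suppose that for each splitting $\delta=(P_-,P_+,P_D)$, its pullback to $L^\circ_-\times_ML^\circ_+$ is $\sum_k\alpha_-^{\delta,k}\alpha_+^{\delta,k}$, with $\alpha_\pm^{\delta,k}\in H^{\mathrm{even}}(L_\pm^\circ)$. Then for every $c\in C$,
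\[
\int_{[\cH_c]^{\red}}\alpha=\sum_{\delta,k}\big\langle\mathsf Z_-(\alpha_-^{\delta,k}),\,\mathsf Z_+(\alpha_+^{\delta,k})\big\rangle .
\]
\end{theorem}

\begin{proof}
By properness and Theorem~\ref{thm:main}, the left side equals $\int_{[\cH^\dagger]^{\red}}\alpha$. Fix one splitting and one term $\alpha_-\alpha_+$. By Lemma~\ref{lem:mu}(1), $\mu_{K_-\times K_+}$ is the lift of $\mu_{K_-}\boxtimes\mu_{K_+}$ through the isomorphism in \eqref{eq:TS}. By Lemma~\ref{lem:mu}(2), (3) and \eqref{eq:splitglue}, the image of $\mathsf Z_-(\alpha_-)\otimes\mathsf Z_+(\alpha_+)$ in $H_*^{\BM}(M')$ is therefore the pushforward of
\[
\rho^*\big(\alpha_-\alpha_+\cap[\cH^\dagger]^{\red}\big).
\]
The class $\eta$ has degree one on every fibre of $\rho$. So its value on this pushforward is $\int_{[\cH^\dagger]^{\red}}\alpha_-\alpha_+$.
\end{proof}

\section{Applications to surfaces}

\begin{corollary}\label{cor:smooth}
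In Setting~\ref{setting}, let $K$ be a connected component of $\cH_0$ on which $n_*\sum_\Xi[\Xi]^{\red}$ is nonzero. Then some subscheme parametrized by $K$ is a flat limit of subschemes of smooth fibres $X_{c,s}$, $c\ne0$.
\end{corollary}

\begin{proof}
Otherwise $K$ misses the closure of $\cH\setminus\cH_0$, so it is the support of a connected component of $\cH$. The map $i_0^!$ vanishes on classes supported over $0$. So $i_0^![\cH]^{\red}$ vanishes on $K$, contrary to Theorem~\ref{thm:main}.
\end{proof}

No orientation is needed here, and the surface class is not assumed to be of Hodge type on any smooth fibre.

\begin{example}\label{ex:plane}
Let $\Pi\subset\PP^5$ be a plane and $\ell$ a general linear form. Let $f$ and $g$ be general forms of degrees $5$ and $6$ vanishing on $\Pi$. Consider the sextics
\[
\ell\,(f+\ell f')+t\,(g+g')=0,\qquad g'\in S_-,\quad f'\in S_+,
\]
where $S_-$ and $S_+$ are neighbourhoods of zero in linear spaces of sextics and quartics. Blowing up $\{\ell=t=0\}$ gives, near $t=0$, a family as in \S\ref{sec:redrel}. Here $D_0=\{\ell=f=0\}$ is a quintic 3-fold and $Y_+$ is a quintic 4-fold. The component $Y_-$ is the blow-up of $\PP^4$ along the surface $\Sigma=D_0\cap\{g+g'=0\}$.

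At $f'=g'=0$, the plane degenerates to $R\cup_\Gamma\Pi$. Here $\Gamma=\Pi\cap D_0$ is a line with normal bundle $\cO(-1)^2$ in $D_0$, and $R\subset Y_-$ is the exceptional ruled surface over $\Gamma$. So $\Gamma$ is an isolated reduced point of $\bM$, and for this component we may take $W$ to be a point. The tangent complexes of $\bL_\pm$ at the two surfaces are the cohomology of their normal bundles. Both are concentrated in degree one, where
\[
H^1(N_{R/Y_-})=H^1(N_{\Gamma/\Sigma})\cong H^0(\cO_\Gamma(6)),
\]
\[
H^1(N_{\Pi/Y_+})\cong H^1(N_{\Pi/Y_+}(-1))=H^0(\cO_\Pi(4))/\C^3 .
\]
These spaces have dimensions $7$ and $12$, and the Kodaira--Spencer maps are the restrictions of $g'$ and $f'$. Choose $S_\pm$ so that these maps are isomorphisms. Then both reduced tangent complexes vanish, and each relative invariant is $\pm1$. Their product is the contribution $\pm1$ of a plane in a smooth sextic found in \cite{BKP}, where the reduction is by $19=7+12$ directions. The unreduced class of this plane is zero.
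\end{example}

\end{document}
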